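# Optimal Seeding of Linear Threshold Dynamics Is Hard to Approximate Beyond $1-1/e$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how large a cascade $k$ stubborn agents can cause in linear threshold dynamics with independent uniform thresholds. Kempe, Kleinberg and Tardos showed in 2003 that greedy selection attains a fraction $1-1/e$ of the optimum. Whether an efficient algorithm can do better has remained open. We prove that doing better by any constant is as hard as Unique Games. The result holds already on simple undirected graphs with unit weights, and on directed acyclic graphs. It matches the greedy guarantee at every constant multiple of the budget. The proof constructs a random walk that a planted seed set meets almost surely, whereas without a planted solution no seed set beats Poisson sampling.

## I. Introduction

A network system is resilient when a disturbance of a few components stays local. To assess this, or to decide where to intervene, one must find the components that can do the most harm. This paper determines how well this can be done efficiently in a basic model of cascades.

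In linear threshold dynamics (LTD) [2], [3], each agent holds one of two states and follows its neighbors once their weighted share passes a threshold. Arditti, Como, Fagnani and Vanelli [1] add an external field that shifts the thresholds, and characterize the networks that reach consensus for every field in a given box. Their criterion tells whether an external attack can disrupt coordination. We consider the quantitative counterpart, optimal seeding [4], [5], in which an attacker makes $k$ agents stubborn and seeks the largest cascade. With independent uniform thresholds, this is the influence maximization problem of Kempe, Kleinberg and Tardos [5].

They proved that the problem is NP-hard and that greedy selection approximates it within $1-1/e$. For their other model, the independent cascade, this factor is optimal on directed networks by Feige's theorem [6], and can be beaten on undirected ones [7]. For LTD, Schoenebeck and Tao [8] proved APX-hardness. With Yu [9], they showed that the greedy algorithm itself is asymptotically no better than $1-1/e$ on undirected graphs. To our knowledge these are the best previous results. They leave a gap between $1-1/e$ and a constant close to one, even for directed weighted networks.

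We close this gap by a reduction from Unique Games. Khot's conjecture [10] asserts that this problem is NP-hard, and a proof has recently been announced [11]. Our reduction does not depend on that proof. It has two consequences:

- no efficient algorithm beats $1-1/e$, even on unweighted undirected or acyclic networks;
- with $\beta k$ seeds, no efficient algorithm can guarantee more than a fraction $1-e^{-\beta}$ of what the best $k$ seeds achieve.

The obstacle to a hardness proof is memory. The influence of a set in LTD is the probability that a random walk meets it. A walk forgets where it came from, so it cannot trace the sets of an arbitrary coverage instance. If its nodes record the number of steps taken, a single layer of nodes intercepts it. We let the nodes carry many noisy cyclic counters instead. A single counter passes zero about once during the walk, but no function with small influences can locate a single step.

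The use of influences to decode a unique game follows [12]. Svensson [13] treats the related problem of meeting all long paths in an acyclic graph. We make the walk acyclic with jumps on many scales, an idea from [14], [15]. The survival estimate uses the functional of Donsker and Varadhan [16] and a standard semigroup inequality [17].

Section II states the results. Section III constructs the walk and treats satisfiable games. Section IV proves the Poisson bound and the main theorem. Three technical proofs are in the Appendices.

### A. Notation

We write $[R]=\{1,\dots,R\}$. Inner products and norms are those of $L^2$ of the relevant probability space, unless indicated otherwise. For a function $F$ on $\mathbb Z_q^R$ with the uniform law, let
$$D_iF(x)=F(x+e_i)-F(x),\qquad I(F)=\max_i\|D_iF\|^2 .$$
Thus $I(F)$ is the largest influence of a coordinate. It is convex in $F$.

## II. Problem statement and main results

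A network has $n$ agents and a nonnegative weight matrix $W$ with zero diagonal. Let $w_i=\sum_jW_{ij}$. Agent $i$ has a state $X_i=\pm1$. When its Poisson clock ticks, it adopts the sign of $\sum_jW_{ij}X_j+h_i$, keeping its state at a tie. We take the $h_i$ independent and uniform on $[-w_i,w_i]$, the range in which both consensus configurations are equilibria [1]. Equivalently, the thresholds are uniform on $[0,1]$.

The attacker fixes a set $\mathcal S$ of *seeds* at $+1$, and all other agents start at $-1$. States can then only increase. Let $\Phi(\mathcal S)$ be the expected number of agents that end at $+1$.

**Proposition 1** ([5]).

(i) *Start at a uniformly random agent and move from $i$ to $j$ with probability $W_{ij}/w_i$. Stop upon repeating an agent, or when $w_i=0$. Then $\Phi(\mathcal S)/n$ is the probability of visiting $\mathcal S$.*

(ii) *$\Phi$ is monotone and submodular. Hence, for fixed $\varepsilon>0$, greedy selection of $\beta k$ seeds attains $(1-e^{-\beta}-\varepsilon)\max_{|\mathcal S|\le k}\Phi(\mathcal S)$ in randomized polynomial time.*

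A *unique game* is a bipartite multigraph with sides $\mathcal O,\mathcal B$ and a permutation $\pi_e$ of $[R]$ on each edge. A labeling $i(\cdot)$ with values in $[R]$ satisfies $e=(o,v)$ if $i(v)=\pi_e(i(o))$. The *value* is the largest fraction of edges satisfied by a labeling. The Unique Games Conjecture states that for every $\zeta>0$ there is $R$ for which it is NP-hard to distinguish value at least $1-\zeta$ from value at most $\zeta$.

**Theorem 1.** *For every $\varepsilon>0$ and $\bar\beta\ge1$ there is $\zeta>0$ with the following property. For each fixed $R$, a unique game can be mapped in polynomial time to an integer $k$ and a simple undirected graph with $n$ agents and unit weights, so that:*

(i) *if the value is at least $1-\zeta$, some set of $k$ seeds has $\Phi(\mathcal S)\ge(1-\varepsilon)n$;*

(ii) *if the value is at most $\zeta$, then for all $\beta\in[0,\bar\beta]$ every set of at most $\beta k$ seeds has*
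$$\Phi(\mathcal S)\le(1-e^{-\beta}+\varepsilon)n .$$

*The same holds with a directed acyclic graph with unit weights.*

*Proof:* See Section IV-C. ∎

**Corollary 1.** *Under the Unique Games Conjecture, on either class of networks it is NP-hard to approximate*

(i) *$\max_{|\mathcal S|\le k}\Phi(\mathcal S)$ within $1-1/e+\varepsilon$, for any $\varepsilon>0$;*

(ii) *the least number of seeds attaining a prescribed influence, within any constant factor.*

*Proof:* For (i), take $\beta=1$. For (ii) with factor $\bar\beta$, take $2\varepsilon<e^{-\bar\beta}$ and the target $(1-\varepsilon)n$. ∎

Most of the proof takes place in the following simpler setting.

**Definition 1.** A *priced walk* is a Markov chain on a finite set $\mathcal Z$ of *nodes*, with an initial law, stopping probabilities, and prices $\nu(z)>0$. A *seeding* is a function $f:\mathcal Z\to[0,1]$. Each visit to $z$ is a *hit* with probability $f(z)$, independently. We put
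$$\operatorname{cost}(f)=\sum_z\nu(z)f(z),\qquad \operatorname{hit}(f)=\mathbb P(\text{at least one hit}).$$
The walk has *depth* $N$ if its nodes have ranks in $[N]$ that strictly increase along transitions.

**Proposition 2.** *Fix $N,\varepsilon,\bar\beta$. Consider priced walks of depth $N$ with polynomially many nodes and polynomially bounded prices. Assume that their initial, transition and stopping probabilities are zero or at least inverse polynomial, and that all data can be computed in polynomial time to inverse-polynomial precision. One can construct in polynomial time an integer $k$ and a network of either class in Theorem 1 such that:*

(i) *if $f$ is $\{0,1\}$-valued and $\operatorname{cost}(f)\le1$, some $k$ seeds have $\Phi(\mathcal S)\ge(\operatorname{hit}(f)-\varepsilon)n$;*

(ii) *if $|\mathcal S|\le\beta k$ with $\beta\le\bar\beta$, some $f$ has $\operatorname{cost}(f)\le(1+\varepsilon)\beta$ and $\Phi(\mathcal S)\le(\operatorname{hit}(f)+\varepsilon)n$.*

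*Proof:* See Appendix C. ∎

**Example 1.** Let a walk pass along a line of nodes of price $\theta$, visiting each independently with probability $\theta$. If $\theta=1$, a single node gives $\operatorname{hit}(f)=1$ at cost $1$. If $\theta$ is small, every seeding of cost $\beta$ has $\operatorname{hit}(f)\le1-e^{-\beta}+O(\theta)$. We need a walk that behaves like the first case when the game is satisfiable, and like the second when it is far from satisfiable.

## III. A walk on a unique game

### A. Construction

Fix integers $q\ge2$, $J\ge1$, $N>2^J$ and reals $\delta,\sigma\in(0,1)$. A *state* is a triple
$$y=(v,r,x)\in\mathcal Y=\mathcal B\times\mathbb Z_N\times\mathbb Z_q^R .$$
In the stationary law, $v$ is the endpoint of a uniform edge, and the *rank* $r$ and the *counters* $x$ are independent and uniform. Two kinds of moves preserve this law.

*Counting.* The operator $P_\tau$ runs the coordinates of $x$ for time $\tau$ as independent rate-one Poisson counters modulo $q$. Its generator is $\sum_iD_i$.

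*Transport.* Choose a uniform edge $e=(o,v)$ at $v$, and then a uniform edge $e'=(o,v')$ at $o$. Replace $(v,x)$ by $(v',x')$, where $x'_{\pi_{e'}(i)}=x_{\pi_e(i)}$. Independently, choose $j$ uniform in $[J]$, and $U,U'$ independent and uniform in $[2^j]$. The *forward transport* $Q_+$ adds $U$ to the rank. The *symmetric transport* $Q$ adds $U-U'$.

On $(v,x)$, transport is an averaging operator followed by its adjoint. It follows that $Q$ is self-adjoint with spectrum in $[0,1]$. It also commutes with $P_\tau$.

**Lemma 1.** $\|Q_+-Q\|\le11/J$.

*Proof:* It suffices to compare the two rank operators at each frequency $\omega\in[-\pi,\pi]$. Their eigenvalues differ by $J^{-1}\sum_j(\psi_j-|\psi_j|^2)$, where $\psi_j=2^{-j}\sum_{u=1}^{2^j}e^{\mathrm i\omega u}$. With $a_j=2^j|\omega|$, the $j$-th term has modulus
$$|\psi_j|\,|1-\psi_j|\le\min\{a_j,2\pi/a_j\}.$$
These bounds sum to at most $4\sqrt{2\pi}<11$. ∎

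A *step* consists of three moves:

1. a transport;
2. counting for time $\delta\sigma$, which leads to the *intermediate state* $(v,r,x)$;
3. counting for time $(1-\delta)\sigma$, which leads to $(v,r,x')$.

The walk starts from a stationary state in stage $\ell=1$. After each step the stage ends with probability $\sigma$, and the walk stops when stage $q$ ends. The node visited by a step is $z=(\ell,v,r,x,x')$. The visited nodes form a Markov chain.

The price of a node is its expected number of visits. So, if $\mu_\ell$ is the probability that a stationary step in stage $\ell$ is a hit,
$$\operatorname{cost}(f)=\sigma^{-1}\sum_{\ell=1}^q\mu_\ell. \tag{1}$$

Using $Q$ or $Q_+$ gives the *symmetric* or the *forward* walk, with the same prices. The *ranked* walk also has these prices. It is the forward walk with ranks represented in $[N]$, stopped when a transition between nodes would wrap the rank around. It has depth $N$.

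### B. Satisfiable games

**Proposition 3.** *If the value is at least $1-\zeta$, the ranked walk has a $\{0,1\}$-valued seeding with cost at most $1$ and*
$$\operatorname{hit}(f)\ge1-\sqrt{2/q}-\delta-q\sigma-\frac q\sigma\Big(2\zeta+\frac{2^J}N\Big).$$

*Proof:* Take an optimal labeling, and let $f$ indicate that $x_{i(v)}=-1$ and $x'_{i(v)}=0$. Then $\mu_\ell\le\sigma/q$, so the cost is at most $1$.

There are $q/\sigma$ steps on average. Each uses two uniform edges and wraps the rank with probability at most $2^J/N$. The last term therefore bounds the probability of a violated edge or a wrap. Outside this event, coordinate $i(v)$ is one and the same counter throughout the walk.

That counter starts uniformly. Its total number $T$ of increments has mean $q$ and variance at most $2q$. It therefore fails to pass from $-1$ to $0$ with probability $\mathbb E(1-T/q)_+\le\sqrt{2/q}$.

A passage produces a hit unless it occurs during move 2, or the counter increments twice in that step. These events have probabilities at most $\delta$ and $q\sigma$. ∎

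## IV. A Poisson bound on hitting

This section proves the converse for the symmetric walk.

**Theorem 2.** *Fix $q,\delta,\bar\beta,\varepsilon$. For every sufficiently small $\sigma$ there is $\zeta>0$, independent of $R,J,N$, such that the following holds. If the value is at most $\zeta$, every seeding of the symmetric walk with cost at most $\bar\beta$ satisfies*
$$\operatorname{hit}(f)\le1-e^{-\operatorname{cost}(f)}+\varepsilon .$$

We use auxiliary constants $C\ge1$, $\kappa,\eta\in(0,1)$, and an integer $B\ge2$, all chosen at the end. The symbol $o(1)$ refers to $\sigma\to0$, with $\zeta\to0$ sufficiently fast as a function of $\sigma$. It is uniform in the game, in $R,J,N$, and in $f$. Constants $C_1,C_2,\dots$ may depend on $q,\bar\beta,C,\kappa,\eta$, but not on $B$ or $\sigma$.

### A. Analysis of a block of steps

The first lemma says that transport destroys influential coordinates, and that predictions of a function without such coordinates move almost continuously.

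**Lemma 2.**

(i) *If the value is at most $\zeta$ and $F:\mathcal Y\to[0,1]$, then*
$$\mathbb E_{v,r}\,I\big((QP_\tau F)(v,r,\cdot)\big)\le\zeta/(4\tau).$$

(ii) *Let $(X_\tau)$ be the stationary counter process, let $\Theta:\mathbb Z_q^R\to[0,1]$, and put $M_\tau=(P_{s-\tau}\Theta)(X_\tau)$. If $b\ge1$, $0\le\tau'-\tau\le\sigma$ and $s-\tau'\ge b\sigma$, then*
$$\mathbb P\big(|M_{\tau'}-M_\tau|>b^{-1/4}\big)\le3e^{-b^{1/4}}+c'I(\Theta)^{c},$$
*where $c\in(0,1)$ and $c'$ depend only on $q,\sigma,b$.*

*Proof:* See Appendix A. ∎

We next remove hits that occur in large bursts. Let $g_\ell(y)$ be the probability that a step in stage $\ell$ with intermediate state $y$ is a hit, so that $\mathbb Eg_\ell=\mu_\ell$. Put
$$G=\sum_{t\ge0}(1-\sigma)^t(P_\sigma Q)^t .$$
Then $Gg_\ell(y)$ is the expected number of hits in the rest of the stage, the current step included.

Set $f$ to zero at all nodes whose intermediate state has $Gg_\ell(y)>C$. By the Markov property, the walk visits such a node with probability at most $\bar\beta/C$. So this lowers $\operatorname{hit}(f)$ by at most $\bar\beta/C$, and does not raise the cost. From now on $f$, $g_\ell$ and $\mu_\ell$ refer to the modified seeding. It satisfies
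$$\mu_\ell\le\bar\beta\sigma,\qquad\langle g_\ell,Gg_\ell\rangle\le C\bar\beta\sigma. \tag{2}$$

Fix a stage and omit its index. A *block* is a sequence of $m$ steps from a stationary state $Y_0$ to a state $Y_m$. Its duration is $s=m\sigma$.

Let $\gamma$ record the initial pair $(v_0,r_0)$ and the choices made by the $m$ transports. For a function $F$ on $\mathcal Y$, let $F^t(x)$ be its value at the state obtained from $(v_0,r_0,x)$ by the first $t$ transports alone. Counting commutes with permutations of the coordinates. Hence there is a stationary counter process $(X_\tau)$, independent of $\gamma$, such that $F(Y_t)=F^t(X_{t\sigma})$. At the $t$-th intermediate state, $F$ takes the value $F^t(X_{\tau_t})$, where $\tau_t=(t-1+\delta)\sigma$.

Let $H_t$ indicate a hit at step $t$, and define
$$H=\sum_{t=1}^mH_t,\qquad \xi=\mathbf 1\{H\ge1\},\qquad \bar H=\sum_{t=1}^{m-1}g^t(X_{\tau_t}).$$
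Let $\mathcal H$ be generated by $\gamma$, $X_0$, and the number of increments of each counter in $[0,s]$. The next lemma finds a block length at which the counters can be treated as frozen.

**Lemma 3.** *For small $\sigma$ there are an integer $m\in[\sigma^{-1/4},\sigma^{-1/2}]$ and a real function $g_\circ$ on $\mathcal Y$ such that the variables*
$$Z_0=\sum_{t=1}^{m-1}g_\circ^t(X_0),\qquad Z_1=\sum_{t=1}^{m-1}g_\circ^t(X_s)$$
*satisfy*
$$\|\mathbb E[\bar H\mid\mathcal H]-Z_0\|^2+\|Z_1-Z_0\|^2\le C_1s/B .$$

*Proof:* See Appendix B. ∎

The following inequality is the core of the argument.

**Lemma 4.** *Take $m$ from Lemma 3. Let $u=QP_{\delta\sigma}F$ with $F:\mathcal Y\to[0,1]$. Put $\varphi=\log(u+\kappa)$ and $\Delta=\varphi(Y_m)-\varphi(Y_0)$. Then*
$$\mathbb E\big[(1-\xi)e^{\Delta}\big]\ge1-(1+4\eta)m\mu-s\big(C_2B^{-1/2}+o(1)\big).$$

*Proof:* Round $\varphi(Y_m)$ randomly to a neighboring multiple $\tilde\varphi$ of $\eta$, choosing $j\eta$ with probability $\theta_j(\varphi(Y_m))$, where $\theta_j(a)=(1-|a/\eta-j|)_+$. Only boundedly many $j$ occur. Let $\mathcal F$ be generated by $\gamma,X_0,\tilde\varphi$, and put
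$$\tilde\Delta=\tilde\varphi-\varphi(Y_0),\qquad h=\mathbb E[H\mid\mathcal F],\qquad\bar h=\mathbb E[\bar H\mid\mathcal F].$$
Then $\tilde\Delta$ is $\mathcal F$-measurable and $|\tilde\Delta-\Delta|\le\eta$.

*Step 1: hits may be replaced by their rates.* We show that
$$\mathbb E|h-\bar h|=o(s). \tag{3}$$
Let $b=\lceil\sqrt m\rceil$. The steps $t>m-b$ contribute at most $2b\mu=o(s)$.

For $t\le m-b$, put $\Theta_j=\theta_j\circ\varphi^m$ and $M^j_\tau=(P_{s-\tau}\Theta_j)(X_\tau)$. Given $\gamma$ and the counters up to time $\tau_t$, the mean of $H_t$ is $g^t(X_{\tau_t})$, and $M^j$ is a martingale. Therefore
$$
\begin{aligned}
\mathbb E\big|\mathbb E[H_t-g^t(X_{\tau_t})\mid\mathcal F]\big|
&=\sum_j\mathbb E\big|\mathbb E[(H_t-g^t(X_{\tau_t}))\Theta_j(X_s)\mid\gamma,X_0]\big|\\
&\le\sum_j\mathbb E\big[H_t\,|M^j_{t\sigma}-M^j_{\tau_t}|\big]\\
&\le\sum_j\Big(b^{-1/4}\mu+\mathbb P\big(|M^j_{t\sigma}-M^j_{\tau_t}|>b^{-1/4}\big)\Big).
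\end{aligned}
$$

The function $\Theta_j$ is obtained from $u^m$ by a map with Lipschitz constant $1/(\eta\kappa)$. Lemma 2(i) thus gives $\mathbb EI(\Theta_j)\le\zeta/(4\delta\sigma\eta^2\kappa^2)$. Apply Lemma 2(ii) conditionally on $\gamma$, and then Jensen's inequality. Since $b\ge\sigma^{-1/8}$, the last line is $o(\sigma)$. Summing over $t$ proves (3).

Now put
$$\hat\xi=\mathbb E[\xi\mid\mathcal F],\qquad \bar\xi=\max\{\hat\xi,\min\{1,\bar h\}\}.$$
Since $\hat\xi\le\min\{1,h\}$, (3) gives
$$\mathbb E\big|\bar\xi-\min\{1,\bar h\}\big|=o(s),\qquad\mathbb E\bar\xi\le m\mu+o(s). \tag{4}$$

*Step 2: hits of small conditional probability are harmless.* Define
$$\xi'=\xi+(1-\xi)\frac{\bar\xi-\hat\xi}{1-\hat\xi},$$
with $0/0=0$. Then $\xi\le\xi'\le1$ and $\mathbb E[\xi'\mid\mathcal F]=\bar\xi$.

Let $c_\eta>0$ be the minimum of $e^a-1-a$ over $|a|\ge\eta$. Stationarity gives $\mathbb E\Delta=0$, and so
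$$
\begin{aligned}
\mathbb E[(1-\xi)e^\Delta]&\ge\mathbb E[(1-\xi')e^\Delta]\\
&\ge1-(1+\eta)\mathbb E\bar\xi-\mathbb E[\bar\xi\tilde\Delta]
+c_\eta\mathbb E\big[(1-\bar\xi)\mathbf 1\{|\tilde\Delta|\ge2\eta\}\big].
\end{aligned}
$$

We have $|\tilde\Delta|\le A:=\log(1+1/\kappa)+1$. Put $\vartheta=\min\{1/4,c_\eta/(2A)\}$. Let $\chi$ be the continuous function that equals $0$ below $\vartheta$, is linear on $[\vartheta,2\vartheta]$, and equals $\min\{a,1\}$ for $a\ge2\vartheta$. It is $2$-Lipschitz. The difference $\bar\xi-\chi(\bar\xi)$ lies in $[0,\min\{\vartheta,\bar\xi\}]$ and vanishes when $\bar\xi\ge1/2$. Hence
$$(\bar\xi-\chi(\bar\xi))\tilde\Delta\le2\eta\bar\xi+c_\eta(1-\bar\xi)\mathbf 1\{|\tilde\Delta|\ge2\eta\}.$$
Substituting this, and then replacing $\tilde\Delta$ by $\Delta$, yields
$$\mathbb E[(1-\xi)e^\Delta]\ge1-(1+4\eta)\mathbb E\bar\xi-\mathbb E[\chi(\bar\xi)\Delta]. \tag{5}$$

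*Step 3: the remaining hits are symmetric under reversal.* The variable $Z_0$ is $\mathcal F$-measurable, and $\bar h=\mathbb E[\mathbb E[\bar H\mid\mathcal H]\mid\mathcal F]$. Lemma 3 therefore gives $\|\bar h-Z_j\|^2\le4C_1s/B$ for $j=0,1$.

For all reals $a,a'$,
$$|\chi(a)-\chi(a')|\le2|a-a'|\mathbf 1\{a>\vartheta/2\}+4|a-a'|^2/\vartheta .$$
Moreover, $\mathbb P(\bar h>\vartheta/2)\le2\bar\beta s/\vartheta$. By the Cauchy–Schwarz inequality and (4),
$$\mathbb E|\chi(\bar\xi)-\chi(Z_j)|\le s\big(C_3B^{-1/2}+o(1)\big),\qquad j=0,1. \tag{6}$$

Applying the transports alone to a uniform $x$ produces a stationary reversible chain $y_0,\dots,y_m$. The sum $Z=\sum_{t=1}^{m-1}g_\circ(y_t)$ is unchanged by reversal. Hence $\mathbb E[\chi(Z)\varphi(y_0)]=\mathbb E[\chi(Z)\varphi(y_m)]$.

Both $X_0$ and $X_s$ are uniform and independent of $\gamma$. Taking $x=X_0$ on the left and $x=X_s$ on the right gives
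$$\mathbb E[\chi(Z_0)\varphi(Y_0)]=\mathbb E[\chi(Z_1)\varphi(Y_m)].$$
Since $|\varphi|\le A$, (6) shows that $|\mathbb E[\chi(\bar\xi)\Delta]|\le s(C_2B^{-1/2}+o(1))$. Together with (4) and (5), this proves the lemma. ∎

### B. Proof of Theorem 2

Let $u_\ell(y)$ be the probability of no further hit when a step of stage $\ell$ is about to start from $y$. Put
$$u_{q+1}=1,\qquad U_\ell=u_\ell+\kappa,\qquad\varphi_\ell=\log U_\ell .$$
For $\ell\le q$, conditioning on the next intermediate state shows that $u_\ell$ has the form required by Lemma 4.

Take the block length $m$ for stage $\ell$, and let $\varrho=(1-\sigma)^m$. With probability $\varrho$ the stage outlasts the next $m$ steps. Otherwise it ends after a random number $T\le m$ of steps, independent of the states. Thus
$$U_\ell(y)\ge\varrho\,\mathbb E_y[(1-\xi)U_\ell(Y_m)]+(1-\varrho)\,\mathbb E_y[U_{\ell+1}(Y_T)-\xi].$$

Divide by $U_\ell(y)$ and average over stationary $y$. Apply Lemma 4 to the first term. For the second, use $e^a\ge1+a$, stationarity of $Y_T$, and $\mathbb E\xi\le m\mu_\ell=o(1)$. Since $\varrho/(1-\varrho)\le1/s$, we obtain
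$$\mathbb E\varphi_\ell\ge\mathbb E\varphi_{\ell+1}-(1+4\eta)\mu_\ell/\sigma-C_2B^{-1/2}-o(1).$$

Sum over $\ell$, and use (1) and Jensen's inequality. After restoring the removed hits, the original seeding satisfies
$$1-\operatorname{hit}(f)\ge\exp\!\big(-(1+4\eta)\operatorname{cost}(f)-qC_2B^{-1/2}-o(1)\big)-\kappa-\bar\beta/C .$$
Choose $C$ large and $\kappa,\eta$ small, then $B$ large, then $\sigma$ small, and finally $\zeta$ small. ∎

### C. Proof of Theorem 1

Let $\varepsilon'$ be small in terms of $\varepsilon$ and $\bar\beta$. Choose the parameters in the following order.

1. Take $q$ and $\delta$ with $\sqrt{2/q}+\delta\le\varepsilon'$.
2. Take $\sigma\le\varepsilon'/q$ small enough for Theorem 2 with budget $2\bar\beta$ and error $\varepsilon'$.
3. Take $J\ge11q/(\sigma\varepsilon')$ and $N\ge2^Jq/(\sigma\varepsilon')$.
4. Take $\zeta\le\sigma\varepsilon'/q$ small enough for Theorem 2.

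If the value is at least $1-\zeta$, Proposition 3 gives a seeding of the ranked walk with cost at most $1$ and $\operatorname{hit}(f)\ge1-5\varepsilon'$.

Suppose the value is at most $\zeta$. Given the lengths of the stages, the probability of no hit is $\langle\mathbf 1,K\mathbf 1\rangle$, where $K$ is a product of $L^2$ contractions with one transport per step. By Lemma 1, replacing $Q$ by $Q_+$ changes the probability of no hit by at most $11q/(\sigma J)\le\varepsilon'$. Stopping at a wrap can only remove hits. So every seeding of the ranked walk with cost at most $2\bar\beta$ satisfies
$$\operatorname{hit}(f)\le1-e^{-\operatorname{cost}(f)}+2\varepsilon'.$$

For fixed $R$, the ranked walk has $O(|\mathcal B|)$ nodes. Its probabilities are sums of products of computable constants, inverse degrees and the inverse number of edges. Proposition 2, with error $\varepsilon'$, therefore applies and gives both claims. ∎

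## V. Conclusion

Under the Unique Games Conjecture, greedy selection is an optimal polynomial-time method for attacking LTD with uniform thresholds. Neither symmetry of the links nor acyclicity helps. On undirected graphs this separates LTD from the independent cascade model, where $1-1/e$ can be beaten [7].

Our networks have large degrees, and our constants grow very quickly as $\varepsilon\to0$. Determining the best ratio for a given maximum degree remains open.

## Appendix A: Proof of Lemma 2

Let $\Theta$ take values in $[0,1]$. Differentiating $P_a((P_{\tau-a}\Theta)^2)$ in $a$ gives
$$P_\tau\Theta^2-(P_\tau\Theta)^2=\int_0^\tau P_a\sum_i(D_iP_{\tau-a}\Theta)^2\,da .$$
The left side is at most $1/4$. Since $D_i$ commutes with $P_a$, Jensen's inequality gives the pointwise bound
$$\sum_i(D_iP_\tau\Theta)^2\le\frac1{4\tau}. \tag{7}$$

(i) By convexity, it suffices to fix the rank after the transport. Let $F_v=(P_\tau F)(v,\cdot)$. For $o\in\mathcal O$, let $F_o$ be the average of the $F_v$ over the edges $e=(o,v)$, with coordinate $\pi_e(i)$ renamed $i$.

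Label $o$ by a coordinate of largest influence on $F_o$. Label $v$ by $i$ with probability at least $4\tau\|D_iF_v\|^2$, which is possible by (7). By convexity, the expected fraction of satisfied edges is at least $4\tau\,\mathbb E_oI(F_o)$. Hence $\mathbb E_oI(F_o)\le\zeta/(4\tau)$.

The function in the statement is an average of permuted copies of the $F_o$. A further use of convexity finishes the proof.

(ii) We use general hypercontractivity [18, Ch. 10]. Let $T_\varrho$ resample each coordinate uniformly with probability $1-\varrho$. Then, for $p>2$,
$$\|T_\varrho F\|_p\le\|F\|_2\qquad\text{if}\quad\varrho\le(p-1)^{-1/2}q^{1/p-1/2}.$$

On one coordinate, $P_{b\sigma/2}$ has positive entries. So it factors as $T_\varrho$ times a doubly stochastic product kernel, for some $\varrho<1$. Consequently there is $p\in(2,3]$, depending only on $q$ and $b\sigma$, such that $\|P_{a/2}F\|_p\le\|F\|_2$ for all $a\ge b\sigma$. Using $|D_iP_a\Theta|\le1$ and (7),
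$$\sum_i\mathbb E|D_iP_a\Theta|^3\le\sum_i\|D_iP_{a/2}\Theta\|_2^p\le\frac{I(\Theta)^{(p-2)/2}}{2b\sigma}. \tag{8}$$

For $a\in[\tau,\tau']$, put $V_a=\sqrt b\,(M_a-M_\tau)$. The martingale $M$ has jumps $d_i=(D_iP_{s-a}\Theta)(X_a)$, each at rate one. By Taylor's formula and (7), the drift of $\cosh V_a$ is
$$\sum_i\big[\cosh(V_a+\sqrt b\,d_i)-\cosh V_a-\sqrt b\,d_i\sinh V_a\big]\le\frac{\cosh V_a}{8\sigma}+c_b\sum_i|d_i|^3,$$
where $c_b$ depends only on $b$. Gronwall's inequality and (8) give
$$\mathbb E\cosh V_{\tau'}\le e^{1/8}\big(1+c_bI(\Theta)^{(p-2)/2}\big).$$
Markov's inequality proves the claim. ∎

## Appendix B: Proof of Lemma 3

The operator $\sum_iD_i$ is normal and commutes with $Q$. Choose an orthonormal basis of joint eigenfunctions $e$, with
$$Qe=\lambda e,\qquad P_\tau e=\exp(-\tau\Lambda)e .$$
Here $\lambda\in[0,1]$ and $\Lambda=\sum_i(1-\omega_i)$ for some $q$-th roots of unity $\omega_i$. Put
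$$\rho=\operatorname{Re}\Lambda,\qquad d=1-(1-\sigma)\lambda\exp(-\sigma\rho).$$
Note that $|\Lambda|\le q\rho$.

*Choice of scale.* For $z=(1-\sigma)\lambda\exp(-\sigma\Lambda)$ we have $\operatorname{Re}(1-z)\ge d$ and
$$|1-z|\le d+q\sigma\rho\exp(-\sigma\rho)\le(q+1)d .$$
Thus $\operatorname{Re}(1-z)^{-1}\ge1/((q+1)^2d)$. By (2),
$$\sum_e\frac{|\langle g,e\rangle|^2}{d}\le C_4\sigma,\qquad C_4=(q+1)^2C\bar\beta. \tag{9}$$

Consider the $B^2$ candidates $m=\lceil\sigma^{-1/4}\rceil B^{2j}$, for $0\le j<B^2$. For small $\sigma$ they all lie between $B$ and $\sigma^{-1/2}$. The ranges $1/B<m\sigma\rho\le B$ are disjoint, so one of them contributes at most $C_4\sigma/B^2$ to (9). Fix this $m$.

Call $e$ *low* if $s\rho\le1/B$, *high* if $s\rho>B$, and *middle* otherwise. Let $g_\circ$ be the projection of $g$ onto the low eigenfunctions. This is a spectral projection of a real symmetric operator, so $g_\circ$ is real.

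*Covariances.* For $\alpha\in[0,1]$, put $e_{t,\alpha}=\mathbb E[e^t(X_{\alpha s})\mid\mathcal H]$, where $e^t$ denotes the eigenfunction $e$ after $t$ transports. Variables arising from distinct basis functions are orthogonal, and
$$\mathbb E\big[e_{t,\alpha}\overline{e_{t',\alpha'}}\big]=\lambda^{|t-t'|}\exp\!\big(-s[\alpha(1-\alpha')\Lambda+\alpha'(1-\alpha)\bar\Lambda]\big). \tag{10}$$

To see this, expand in characters. Given that counter $i$ increments $k_i$ times, its number of increments by time $\alpha s$ is binomial. The conditional mean of a character is therefore its value at $X_0$ times $\prod_i(1-\alpha+\alpha\omega_i)^{k_i}$. Distinct characters are orthogonal because $X_0$ is uniform. Averaging over the independent Poisson variables $k_i$ gives the exponential in (10). Averaging over $\gamma$ gives a matrix element of $Q^{|t-t'|}$, which accounts for the remaining factor and for the orthogonality.

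We now sum over $1\le t,t'<m$, taking $\alpha=\tau_t/s$ for $\bar H$, $\alpha=0$ for $Z_0$, and $\alpha=1$ for $Z_1$. Since $d\le\sigma+(1-\lambda)+\sigma\rho$,
$$S:=\sum_{t,t'}\lambda^{|t-t'|}\le m\min\Big\{m,\frac2{1-\lambda}\Big\}\le\frac{m(3+s\rho)}d .$$

*Low eigenfunctions.* Every exponential in (10) is within $q/B$ of $1$. Per unit of $|\langle g,e\rangle|^2$, the contribution to either squared norm in the lemma is at most $4qS/B\le16qm/(Bd)$.

*Middle eigenfunctions.* The contribution to the first squared norm is at most $S\le m(3+B)/d$.

*High eigenfunctions.* Use
$$\alpha(1-\alpha')+\alpha'(1-\alpha)\ge\tfrac12\big(|\alpha-\alpha'|+\min\{\alpha,1-\alpha\}\big).$$
With $a=\exp(-\sigma\rho/2)$, the contribution is at most
$$\frac2{1-\lambda a}\sum_ta^{\min\{t-1,m-t\}}.$$
Here $\sigma\rho>B/m\ge\sigma$, so $\sigma\le3(1-a)$ and $d\le\sigma+2(1-\lambda a)\le5(1-\lambda a)$. The sum over $t$ is at most $2+4/(\sigma\rho)\le6m/B$. The contribution is thus at most $60m/(Bd)$.

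Multiply these bounds by $|\langle g,e\rangle|^2$ and sum, using (9) and the choice of $m$. The total is at most $C_1m\sigma/B$. ∎

## Appendix C: Proof of Proposition 2

*Equalizing prices.* Let $M=\lceil2|\mathcal Z|/\varepsilon\rceil$. Split each node $z$ into $M_z\in[M\nu(z),M\nu(z)+2]$ copies, one of which is chosen uniformly at each visit. Discard copies that are never visited.

For copies $y,y'$, let $\iota(y)$, $F(y,y')$ and $F(y,\partial)$ be the probabilities of starting at $y$, of using the transition $y\to y'$, and of stopping at $y$. The probability of visiting $y$ is
$$V(y)=\iota(y)+\sum_{y''}F(y'',y)=F(y,\partial)+\sum_{y'}F(y,y').$$
Since the depth is fixed, all these numbers are zero or at least inverse polynomial.

*The graph.* Choose constants $L\gg N/\varepsilon$ and $d_0\gg L^N/\varepsilon$. Let $K$ be a sufficiently large polynomial in the input size, and let $p\in(3KL^N,6KL^N)$ be prime. In this appendix $o(1)$ is an error that can be made arbitrarily small by the choice of $K$. Multiplicities are rounded to integers with relative error $o(1)$. Write $r(y)$ for the rank of $y$.

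- Replace each $y$ by $p$ agents $(y,a)$, $a\in\mathbb Z_p$, called *clones*.
- Join $(y,a)$ to $(y',a+j^2)$ for $1\le j\le KL^{r(y)}F(y,y')$. These neighbors are distinct because $j<p/2$.
- Attach $K\iota(y)$ leaves to each clone of $y$.
- Give each clone of $y$ a further $KL^{r(y)}F(y,\partial)$ *exit edges*. Bundle the exit edges into groups of at most $d_0$ from distinct clones, with all but a fraction $o(1)$ of the groups full. Attach each group to a new *trap* agent.
- Partition the traps into cliques of size $d_0^4$, padding the last clique.

Put $k=p\lfloor(1+\varepsilon)M\rfloor$.

There are $(1+o(1))pK$ leaves, $o(pK)$ clones and at most $(1+o(1))pKL^N/d_0$ traps. So all but a fraction $O(L^N/d_0)+o(1)$ of the agents are leaves. In Proposition 1(i) we may therefore start from a uniform leaf. That leaf is a seed with probability $o(1)$.

*The walk on the clones.* Call an edge at a clone *forward* if it is an exit edge or leads to a higher rank. Up to factors $1+o(1)$, a clone of $y$ has $KL^{r(y)}V(y)$ forward edges and at most $KL^{r(y)-1}V(y)$ others. Except with probability $N/L+o(1)$, the walk thus agrees with one that takes only forward edges until it reaches a trap. This forward walk repeats no agent. Its projection onto the copies is within $o(1)$ of the priced walk in total variation.

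Condition on the projection $y_1,\dots,y_T$, where $T\le N$. The coordinate $a$ starts uniformly and receives independent increments $j^2$. Incomplete quadratic Gauss sums satisfy [19, Ch. 12]
$$\Big|\sum_{j\le w}e^{2\pi\mathrm i cj^2/p}\Big|=O(\sqrt p\log p)\qquad(c\not\equiv0\bmod p,\ w<p).$$
Every nonzero multiplicity is at least $K$ divided by a fixed polynomial. Hence each increment operator is within $o(1)$ of uniform resampling in operator norm.

Let $f(y)$ be the fraction of clones of $y$ that are seeds. The conditional probability of avoiding all seeded clones is then $\prod_t(1-f(y_t))+o(1)$. Define $f(z)$ by averaging over the copies of $z$, with $f(z)=0$ for discarded nodes. The forward walk meets a seeded clone with probability $\operatorname{hit}(f)+o(1)$.

*The traps.* In a clique, the walk repeats an agent after $O(d_0^2)$ steps on average. At each step it leaves with probability $O(d_0^{-3})$. So it leaves before stopping with probability $O(1/d_0)$.

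A given exit edge is used by the forward walk with probability at most $2/(pK)$, and a clique has at most $d_0^5$ exit edges. The probability of entering a clique that contains a seed is therefore at most $2\bar\beta kd_0^5/(pK)=o(1)$.

*Conclusion.* We have shown that $|\Phi(\mathcal S)/n-\operatorname{hit}(f)|\le\varepsilon$ whenever $|\mathcal S|\le\bar\beta k$. Also, $\operatorname{cost}(f)\le|\mathcal S|/(pM)$, which gives (ii).

For (i), seed all clones of the nodes where $f=1$. Their number is at most $p(M+2|\mathcal Z|)$, and hence at most $k$.

For the acyclic version, keep only the links from leaves to clones and the forward links of clones. The walk then stops at the first trap, and the same estimates apply. ∎
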